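\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sF}{\mathcal{F}}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\RHom}{RHom}
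\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\cone}{cone}

\title{Sharp counterexamples to Peskine--Szpiro's conjectures:\\ complete intersections and isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Peskine--Szpiro's dimension inequality fails over factorial complete intersections of every codimension $r\geq 2$, by the largest possible amount $r-1$. It fails even for two modules of finite projective dimension, over complete intersections of codimension at least three and over Gorenstein isolated singularities. We also determine exactly which values the four invariants in Peskine--Szpiro's conjectures can take.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Serre \cite{Serre} proved that if two closed subsets of the spectrum of a regular local ring meet only at the closed point, then their dimensions add up to at most the dimension of the ring. This is false over singular rings, as one sees from two planes in the cone $xw=yz$. In \cite{PS73}, Peskine--Szpiro proposed that the regularity of the ring can be traded for the finiteness of the projective dimension of a module supported on one of the two subsets.

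All rings in this paper are Noetherian, and modules are finitely generated unless we say otherwise. We call a pair $(M,N)$ of nonzero modules over a local ring $R$ \emph{admissible} if $\pd(M)<\infty$ and $M\otimes_RN$ has finite length. The intersection theorem \cite{PS73,RobertsNIT} states that $\dim(N)\leq\pd(M)$ for every admissible pair. The following three statements were expected to accompany it.

\begin{conjecture}[Peskine--Szpiro]\label{conj: PS}
For every admissible pair $(M,N)$ over a local ring $R$:
\begin{enumerate}
\item[$(i)$] \emph{(dimension inequality)} $\dim(M)+\dim(N)\leq\dim(R)$;
\item[$(ii)$] \emph{(strong intersection conjecture)} $\dim(N)\leq\grade(M)$;
\item[$(iii)$] \emph{(grade conjecture)} $\grade(M)+\dim(M)=\dim(R)$.
\end{enumerate}
\end{conjecture}

Over a Cohen--Macaulay ring $(iii)$ holds, and $(i)$ is equivalent to $(ii)$. Ma \cite{Ma} recently disproved all three statements, by patching modules built from the example of Dutta--Hochster--McLaughlin \cite{DHM} over a fiber product. KC \cite{KC} then used patching to disprove $(i)$ over a three-dimensional Gorenstein ring with two components. He also disproved it for two modules of finite projective dimension over a five-dimensional Cohen--Macaulay fiber product, answering \cite[Question 3]{Ma}.

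The rings in these examples are reducible. As far as we know, $(i)$ has remained open for domains, and also for complete intersections, where Hochster \cite{Hochster} settled the case of hypersurfaces (see \cite[Section 8]{Dao} and \cite{BJT} for work in higher codimension). We show that Hochster's theorem does not extend to any larger codimension. Throughout, $k$ is an arbitrary field, and all our examples are complete local $k$-algebras.

\begin{theorem}\label{thm: CI}\leavevmode
\begin{enumerate}
\item For every $r\geq2$, there is a factorial complete intersection $R$ of codimension $r$ with an admissible pair satisfying
\[\dim(M)+\dim(N)=\dim(R)+r-1.\]
\item For every $r\geq3$, there is a factorial complete intersection $R$ of codimension $r$ with an admissible pair satisfying $\pd(N)<\infty$ and
\[\dim(M)+\dim(N)=\dim(R)+r-2.\]
\item The dimension inequality fails over the three-dimensional complete intersection
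\[k[[x_1,x_2,y_1,y_2,y_3]]/(x_1y_1+x_2y_2,\ x_1y_2+x_2y_3).\]
It fails over a normal complete intersection domain of dimension four. It fails for two modules of finite projective dimension over a normal complete intersection domain of dimension five.
\end{enumerate}
\end{theorem}

Outside the class of complete intersections, the failure is as large as it can be, even at an isolated singular point.

\begin{theorem}\label{thm: isolated}
For every $d\geq4$, there is a $d$-dimensional Gorenstein normal local domain with an isolated singularity that has
\begin{enumerate}
\item an admissible pair with $\dim(M)=d-2$ and $\dim(N)=d-1$;
\item for all $0\leq m,n\leq d-2$, an admissible pair with $\dim(M)=m$, $\dim(N)=n$ and $\pd(N)<\infty$.
\end{enumerate}
\end{theorem}

Our third result determines how far the three statements can fail over arbitrary local rings.

\begin{theorem}\label{thm: range}
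Let $d,g,m,n$ be nonnegative integers. There is a local ring of dimension $d$ with an admissible pair satisfying $\grade(M)=g$, $\dim(M)=m$ and $\dim(N)=n$ if and only if one of the following holds:
\begin{enumerate}
\item[(a)] $d=g+m$ and $n\leq g$;
\item[(b)] $g\geq2$, \ $m\geq1$, \ $g+m\leq d\leq g+2m$, \ and \ $n\leq g+m$.
\end{enumerate}
\end{theorem}

Condition (a) is what Conjecture~\ref{conj: PS} predicts. The inequalities in (b) are easy consequences of the intersection theorem, so the content of Theorem~\ref{thm: range} is that nothing more is true. For instance, for every $m\geq 1$ there is a module of finite projective dimension, grade two and dimension $m$ over a ring of dimension $2m+2$.

All three theorems come from one construction, which uses neither patching nor the example in \cite{DHM}. Over a Cohen--Macaulay local ring, we give a necessary and sufficient $K$-theoretic condition for a sheaf on the complement of a complete intersection to extend to a module of finite projective dimension (Theorem~\ref{thm: extension}). Hypersurface sections satisfy this condition for a trivial reason.

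The following positive results show in what sense the examples are optimal.
\begin{enumerate}
\item Over a complete intersection of codimension $r\geq1$, every admissible pair satisfies $\dim(M)+\dim(N)\leq\dim(R)+r-1$. This follows from Hochster's argument, see Proposition~\ref{prop: CI bound}; in the ramified case it relies on the recent proofs of Serre's positivity conjecture \cite{OpenAI,MaPositivity,Lau}. Thus Theorem~\ref{thm: CI}(1) is sharp for every $r$.
\item Conjecture~\ref{conj: PS} holds if $\dim(M)=0$ or $\dim(M)\geq\dim(R)-1$, see Proposition~\ref{prop: numerical bounds}. Hence the dimensions of the modules in Theorem~\ref{thm: isolated} are the largest possible for a counterexample over a domain. The dimensions three, four and five in Theorem~\ref{thm: CI}(3) are the smallest possible, see Corollary~\ref{cor: minimal}.
\item The grade conjecture holds over equidimensional catenary rings \cite[Appendix]{AF}. So the complete rings realizing $d>g+m$ in Theorem~\ref{thm: range} cannot be equidimensional.
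\end{enumerate}

For two modules of finite projective dimension over a complete intersection, our lower bound $r-2$ and the upper bound $r-1$ differ by one. We have not been able to close this gap. Its first case is the following.

\begin{question}
Does the dimension inequality hold for admissible pairs with $\pd(N)<\infty$ over complete intersections of codimension two?
\end{question}

The paper is organized as follows. Section~\ref{sec: complexes} shows how to replace a perfect complex by a module, and Section~\ref{sec: extension} deduces the extension theorem. Sections~\ref{sec: CI}, \ref{sec: isolated} and \ref{sec: grade} prove Theorems~\ref{thm: CI}, \ref{thm: isolated} and \ref{thm: range}, respectively. Appendix~\ref{app: positive} proves the upper bounds quoted above.

\section{The counterexamples}

We begin with the idea, in the case of the three-dimensional ring $R$ of Theorem~\ref{thm: CI}(3). Its spectrum contains the plane $V=V(y_1,y_2,y_3)$ and the three-space $W=V(x_1,x_2)$, which meet only at the closed point. The ring is regular along $V\setminus\{\m\}$, so $\sO_V$ is a perfect complex on the punctured spectrum $U$. The line $Z=V\cap V(x_1)$ is a principal divisor on $V$, so $[\sO_Z]=[\sO_V]-[\sO_V]=0$ in $K_0(U)$. By a theorem of Thomason--Trobaugh, $\sO_Z|_U$ extends to a perfect complex over $R$. The cohomology of this complex in nonzero degrees has finite length, and we can remove it because $R$ is Cohen--Macaulay. The result is a module $M$ of finite projective dimension with support $Z$, and
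\[\dim(M)+\dim(R/(x_1,x_2))=1+3>3.\]
To give the second module finite projective dimension as well, we cut $W$ by a hypersurface in the same way. This needs rings in which $\dim(V)+\dim(W)$ is larger. Moreover $W$ meets the singular locus in positive dimension, so we must be able to modify complexes along closed sets larger than $\{\m\}$.

Roberts--Srinivas \cite{RS} used the localization theorem of Thomason--Trobaugh to construct modules of finite length and finite projective dimension. The use of quotients by regular sequences to turn complexes of finite length cohomology into modules can be found in \cite[Proposition 2]{RS}. Section~\ref{sec: complexes} adapts that technique to complexes with larger support.

\subsection{From perfect complexes to modules}\label{sec: complexes}
Complexes are indexed cohomologically, and $K^\vee=\RHom_R(K,R)$. For an open subset $U\subseteq\Spec(R)$, we write $K|_U$ for the associated complex of sheaves on $U$ and $H^i(U,K)$ for its hypercohomology. If $I$ is generated by a given regular sequence $x_1,\dots,x_h$, we set $I_n=(x_1^n,\dots,x_h^n)$. The Koszul complex shows that $I_n$ and $R/I_n$ have finite projective dimension and that $(R/I_n)^\vee\cong (R/I_n)[-h]$.

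\begin{lemma}\label{lem: kill}
Let $I$ be an ideal of a ring $R$ generated by a regular sequence, and let $U=\Spec(R)\setminus V(I)$. Let $K$ be a perfect complex with $H^j(K)=0$ for $j>i$, and suppose that the restriction map $H^i(K)\to H^i(U,K)$ is zero. Then there are an integer $n$, a finite direct sum $T$ of copies of $R/I_n$, and a morphism $T[-i]\to K$ in $D(R)$ whose cone has no cohomology in degrees $\geq i$.
\end{lemma}
\begin{proof}
The sequence $H^i_I(K)\to H^i(K)\to H^i(U,K)$ is exact, and $H^i_I(K)=\varinjlim_n\Ext^i_R(R/I_n,K)$. Thus for $n\gg0$, each of finitely many generators $R[-i]\to K$ of $H^i(K)$ factors through $(R/I_n)[-i]$. The sum of these factorizations is a morphism $T[-i]\to K$ that is surjective on $H^i$. The long exact sequence of its cone gives the claim.
\end{proof}

\begin{proposition}\label{prop: complex to module}
Let $(R,\m)$ be a Cohen--Macaulay local ring, let $I$ be generated by a regular sequence $x_1,\dots,x_h\in\m$ with $h\geq 1$, and let $U=\Spec(R)\setminus V(I)$. Suppose $K$ is a perfect complex over $R$ such that $K|_U$ is isomorphic to a sheaf $\sF$ placed in degree zero. Then there is an $R$-module $M$ of finite projective dimension with $M|_U\cong\sF$.
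\end{proposition}
\begin{proof}
We use descending induction on $h\leq\dim(R)$. In the first two steps we replace $K$ by other perfect complexes, without changing $K|_U$. In particular, $H^i(K)$ is always supported in $V(I)$ for $i\neq0$.

\smallskip
\emph{Step 1: we may assume $H^i(K)=0$ for all $i>0$.}
Suppose that the top nonzero cohomology of $K$ is in degree $i>0$. Choose $n$ with $I_nH^i(K)=0$ and set $K_1=I_n\otimes_R^{\mathbb L}K$. This complex is perfect, the natural map $K_1\to K$ is an isomorphism over $U$, and $H^j(K_1)=0$ for $j>i$. The induced map
\[H^i(K_1)=I_n\otimes_RH^i(K)\longrightarrow H^i(K)\]
is multiplication, hence zero. The restriction map $H^i(K_1)\to H^i(U,K_1)\cong H^i(U,K)$ factors through it, so it is zero too. Apply Lemma~\ref{lem: kill} to $K_1$. The resulting cone is perfect, restricts to $\sF$ on $U$, and has no cohomology in degrees $\geq i$. We replace $K$ by this cone and repeat.

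\smallskip
\emph{Step 2: we may assume in addition that $H^i(K)_\p=0$ for all $i<0$ and all minimal primes $\p$ of $I$.}
Let $S$ be the localization of $R$ at the complement of the union of the minimal primes of $I$. Its maximal ideals have height $h$, and $U_S=\Spec(S)\setminus V(IS)$ is the set of its nonmaximal primes. Write $K_S=K\otimes_RS$.

The cohomology sheaves of $K_S^\vee$ on $U_S$ are the sheaves $\mathcal{E}xt^j(\sF,\sO)$. If the $j$-th one is nonzero at $\q\in U_S$, then
\[j\leq\pd_{R_\q}(\sF_\q)\leq\height(\q)\leq h-1.\]
So its support is empty or has dimension at most $h-1-j$. By Grothendieck's vanishing theorem, $H^a(U_S,\mathcal{E}xt^j(\sF,\sO))=0$ when $a+j\geq h$. The hypercohomology spectral sequence then gives
\begin{equation}\label{eqn: vanishing}
H^p(U_S,K_S^\vee)=0\quad\text{for all }p\geq h.
\end{equation}

Suppose that the top nonzero cohomology of $K_S^\vee$ is in degree $p>h$. By (\ref{eqn: vanishing}) and Lemma~\ref{lem: kill} applied over $S$, there are a finite direct sum $T$ of copies of some $R/I_n$ and a morphism $T_S[-p]\to K_S^\vee$ whose cone has no cohomology in degrees $\geq p$. Since $T$ is perfect, a multiple of this morphism by a unit of $S$ is the localization of a morphism $\varphi\colon T[-p]\to K^\vee$ in $D(R)$. Set $K'=\cone(\varphi)^\vee$. It is perfect and sits in an exact triangle
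\[K'\to K\to T[p-h]\xrightarrow{+1}.\]
Hence $K'|_U\cong\sF$. As $T[p-h]$ is concentrated in degree $h-p<0$, we still have $H^i(K')=0$ for $i>0$. By construction $(K'_S)^\vee$ has no cohomology in degrees $\geq p$. Repeating this, we may assume that $K_S^\vee$ has no cohomology in degrees $>h$.

Now let $\p$ be a minimal prime of $I$. By Nakayama's lemma, the minimal free complex representing $K_\p$ is concentrated in degrees $-h,\dots,0$. Its cohomology in negative degrees has finite length, and $\depth(R_\p)=h$. By the acyclicity lemma \cite[I (1.8)]{PS73}, this cohomology vanishes.

\smallskip
\emph{Step 3: the induction.}
The closed set $Y=\bigcup_{i\neq0}\Supp H^i(K)$ lies in $V(I)$ and contains no minimal prime of $I$. If $Y$ is empty, which is forced when $h=\dim(R)$, we take $M=H^0(K)$. Otherwise, since $R/I$ has no embedded primes, prime avoidance gives a nonzerodivisor $x_{h+1}\in\m$ on $R/I$ that vanishes on $Y$. Then $K$ is a sheaf in degree zero on the complement $U'$ of $V(x_1,\dots,x_{h+1})$. By induction there is a module $M$ of finite projective dimension with $M|_{U'}\cong K|_{U'}$. Since $U\subseteq U'$, we are done.
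\end{proof}

\subsection{An extension theorem}\label{sec: extension}
For a Noetherian scheme $X$, let $K_0(X)$ be the Grothendieck group of perfect complexes on $X$. We use the following result of Thomason--Trobaugh \cite[Key Proposition 5.2.2(a)]{TT}. \emph{A perfect complex on an open subscheme $U\subseteq X$ is isomorphic, in the derived category of $U$, to the restriction of a perfect complex on $X$ if and only if its class lies in the image of $K_0(X)\to K_0(U)$.}

\begin{theorem}\label{thm: extension}
Let $(R,\m)$ be a Cohen--Macaulay local ring, let $I\subseteq\m$ be generated by a regular sequence of positive length, and let $U=\Spec(R)\setminus V(I)$. Let $\sF$ be a coherent sheaf on $U$ whose stalks have finite projective dimension. Then $\sF$ is the restriction of an $R$-module of finite projective dimension if and only if $[\sF]\in\mathbb{Z}\cdot[\sO_U]$ in $K_0(U)$.
\end{theorem}
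\begin{proof}
The sheaf $\sF$ is a perfect complex on $U$. Since $R$ is local, the image of $K_0(\Spec(R))$ in $K_0(U)$ is $\mathbb{Z}\cdot[\sO_U]$, so the condition is necessary. If it holds, then $\sF$ extends to a perfect complex over $R$ by Thomason--Trobaugh, and Proposition~\ref{prop: complex to module} applies.
\end{proof}

\begin{corollary}\label{cor: cut}
Let $R$ and $I$ be as in Theorem~\ref{thm: extension}. Let $P$ be a prime such that $R_\p$ is regular for all $\p\in V(P)\setminus V(I)$, and let $u\in\m\setminus P$. Then there is an $R$-module $M$ of finite projective dimension with
\[V(P,u)\setminus V(I)\ \subseteq\ \Supp(M)\ \subseteq\ V(P,u)\cup V(I).\]
If $\dim(R/I)<\dim(R/P)-1$, then $\dim(M)=\dim(R/P)-1$. If $I$ is $\m$-primary and $\dim(R/P)\geq2$, then $\Supp(M)=V(P,u)$.
\end{corollary}
\begin{proof}
All terms of the exact sequence $0\to R/P\xrightarrow{u}R/P\to R/(P,u)\to0$ are perfect on $U$. Hence the class of $R/(P,u)$ in $K_0(U)$ is zero, and Theorem~\ref{thm: extension} gives $M$ with $M|_U\cong (R/(P,u))|_U$. The remaining assertions follow because $\dim(R/(P,u))=\dim(R/P)-1$.
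\end{proof}

The set $V(I)$ may become part of the support of $M$, so we need to keep it away from the second module.

\begin{lemma}\label{lem: avoidance}
Let $(R,\m)$ be a Cohen--Macaulay local ring and let $\fa,\fb\subseteq\m$ be ideals such that $\fa+\fb$ is $\m$-primary. If $\dim(R/\fb)\leq s\leq\height(\fa)$, then there is an ideal $I\subseteq\fa$, generated by a regular sequence of length $s$, such that $I+\fb$ is $\m$-primary.
\end{lemma}
\begin{proof}
Suppose that $i<s$ and that $x_1,\dots,x_i\in\fa$ is a regular sequence with $\dim R/(\fb,x_1,\dots,x_i)\leq s-i$. The ideal $\fa$ lies in no associated prime of $(x_1,\dots,x_i)$, since these have height $i$. It also lies in no nonmaximal prime containing $\fb$. So we can choose $x_{i+1}\in\fa$ outside the associated primes of $(x_1,\dots,x_i)$ and outside the nonmaximal minimal primes of $(\fb,x_1,\dots,x_i)$, and continue.
\end{proof}

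The next statement converts a large enough failure of the dimension inequality for two primes into a counterexample to Conjecture~\ref{conj: PS}. For a prime $P$ of a complete local ring $R$, let $\fa_P$ be the radical ideal of the closed set $\{\m\}\cup(V(P)\cap\Sing(R))$, and put $\sigma(P)=\dim(R/\fa_P)$.

\begin{proposition}\label{prop: transfer}
Let $(R,\m)$ be a complete Cohen--Macaulay local ring of dimension $d$. Let $P,Q$ be primes such that $P+Q$ is $\m$-primary, and set $a=\dim(R/P)$ and $b=\dim(R/Q)$.
\begin{enumerate}
\item If $a+b\geq d+2$ and $\sigma(P)\leq d-b$, then there is an admissible pair $(M,R/Q)$ with $\dim(M)=a-1$.
\item If $a+b\geq d+3$, $\sigma(P)\leq d-b+1$ and $\sigma(Q)\leq d-a+1$, then there is an admissible pair $(M,N)$ with $\pd(N)<\infty$, $\dim(M)=a-1$ and $\dim(N)=b-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
In both cases $a,b\geq2$. Fix $u\in\m\setminus P$ and $v\in\m\setminus Q$.

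(1) We have $\height(\fa_P)\geq b$. Lemma~\ref{lem: avoidance}, with $\fa=\fa_P$, $\fb=Q$ and $s=b$, gives $I\subseteq\fa_P$ with $V(I)\cap V(Q)=\{\m\}$ and $\dim(R/I)=d-b<a-1$. By Corollary~\ref{cor: cut} there is a module $M$ of finite projective dimension and dimension $a-1$ supported in $V(P)\cup V(I)$. This set meets $V(Q)$ only at $\m$.

(2) Set $\fb=(Q,v)\cap\fa_Q$. Then $V(\fb)\subseteq V(Q)$, and $\dim(R/\fb)=b-1$ because $\sigma(Q)\leq d-a+1\leq b-2$. Also $\height(\fa_P)\geq b-1$. Lemma~\ref{lem: avoidance}, with $s=b-1$, gives $I\subseteq\fa_P$ with $V(I)\cap V(\fb)=\{\m\}$ and $\dim(R/I)=d-b+1<a-1$. By Corollary~\ref{cor: cut} there is a module $M$ of finite projective dimension and dimension $a-1$ supported in $V(P)\cup V(I)$. Thus
\[\Supp(M)\cap V(Q,v)=\{\m\}\qquad\text{and}\qquad\Supp(M)\cap V(\fa_Q)=\{\m\}.\]
Since $\height(\fa_Q)\geq a-1$, we can apply Lemma~\ref{lem: avoidance} again, to $\fa_Q$ and $\Ann_R(M)$ with $s=a-1$. We get $J\subseteq\fa_Q$ with $V(J)\cap\Supp(M)=\{\m\}$ and $\dim(R/J)=d-a+1<b-1$. Corollary~\ref{cor: cut}, applied to $J$, $Q$ and $v$, gives a module $N$ of finite projective dimension and dimension $b-1$ supported in $V(Q,v)\cup V(J)$. This set meets $\Supp(M)$ only at $\m$.
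\end{proof}

\subsection{Counterexamples over complete intersections}\label{sec: CI}
We use the elementary direction of the Jacobian criterion. If $f_1,\dots,f_r$ lie in a prime $\p$ of a power series ring over $k$, and their Jacobian matrix has rank $r$ over the residue field $\kappa(\p)$, then they are part of a regular system of parameters at $\p$.

For $2\leq r\leq n$, set
\[R_{n,r}=\frac{k[[x_1,\dots,x_n,y_1,\dots,y_{n+r-1}]]}{(f_1,\dots,f_r)},\qquad f_i=\sum_{j=1}^nx_jy_{i+j-1}.\]
Let $P=(y_1,\dots,y_{n+r-1})$ and $Q=(x_1,\dots,x_n)$. Then $P+Q=\m$, and the quotients by $P$ and $Q$ are power series rings of dimensions $n$ and $n+r-1$.

\begin{lemma}\label{lem: Hankel}
The ring $R_{n,r}$ is a complete intersection of codimension $r$ and dimension $2n-1$. Its singular locus lies in $V(Q)$ and has dimension at most $2r-2$. If $n\geq r+2$, then $R_{n,r}$ is factorial.
\end{lemma}
\begin{proof}
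For vectors $t=(t_1,\dots,t_r)$ and $x=(x_1,\dots,x_n)$ over a field, the coefficient of $y_l$ in $\sum_it_if_i$ is the coefficient of $z^{l-1}$ in the product $\big(\sum_it_iz^{i-1}\big)\big(\sum_jx_jz^{j-1}\big)$. Therefore
\begin{equation}\label{eqn: nondegenerate}
\text{the linear form }\textstyle\sum_{i,j}t_ix_jy_{i+j-1}\text{ in $y$ is nonzero whenever }t\neq0\text{ and }x\neq0.
\end{equation}
So the matrix $(\partial f_i/\partial y_l)$ has rank $r$ at every prime of the power series ring that does not contain $(x_1,\dots,x_n)$. At such primes of $V(f_1,\dots,f_r)$, the $f_i$ are part of a regular system of parameters. All other primes have height at least $n\geq r$. Hence $f_1,\dots,f_r$ is a regular sequence of quadrics, and $\Sing(R_{n,r})\subseteq V(Q)$.

A singular point of $V(Q)$ lies in the locus where the $r\times n$ matrix $(\partial f_i/\partial x_j)=(y_{i+j-1})$ has rank less than $r$. This locus is defined by a homogeneous ideal, so we may compute its dimension in $\mathbb{A}^{n+r-1}$ over $\overline{k}$. There it is the union, over $t\in\mathbb{P}^{r-1}$, of the linear spaces
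\[\Big\{y:\ \sum_it_iy_{i+j-1}=0\ \text{ for }j=1,\dots,n\Big\}.\]
By (\ref{eqn: nondegenerate}) the $n$ equations are linearly independent, so each space has dimension $r-1$. The union therefore has dimension at most $2r-2$.

If $n\geq r+2$, the singular locus has codimension at least $2(n-r)+1\geq5$. By Grothendieck's theorem \cite[XI, Corollaire 3.14]{SGA2}, a local complete intersection that is regular in codimension three is factorial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: CI}]
For $R_{n,r}$, in the notation of Proposition~\ref{prop: transfer}, we have
\[d=2n-1,\quad a=n,\quad b=n+r-1,\quad a+b=d+r,\quad\sigma(P)=0,\quad\sigma(Q)\leq2r-2.\]
Proposition~\ref{prop: transfer}(1) applies for all $2\leq r\leq n$ and gives an admissible pair with
\[\dim(M)+\dim(N)=a+b-1=d+r-1.\]
Taking $n\geq r+2$ proves (1), and taking $n=r=2$ gives the first example in (3).

If $r\geq3$ and $n\geq2r-2$, then $\sigma(Q)\leq n=d-a+1$. So Proposition~\ref{prop: transfer}(2) applies and gives two modules of finite projective dimension with
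\[\dim(M)+\dim(N)=a+b-2=d+r-2.\]
Taking $n\geq\max\{r+2,2r-2\}$ proves (2).

For the other two examples in (3), let $n\in\{3,4\}$ and consider
\[T_n=\frac{k[[x_1,\dots,x_n,y_1,\dots,y_n]]}{(x_1y_1-x_ny_n,\ \dots,\ x_{n-1}y_{n-1}-x_ny_n)}.\]
Since $x_1y_1,\dots,x_ny_n$ is a regular sequence, $T_n$ is a complete intersection of dimension $d=n+1$. If the Jacobian matrix drops rank at $\p$, then $\sum_it_i(y_i\,dx_i+x_i\,dy_i)=0$ over $\kappa(\p)$ for some $t\neq0$ with $\sum_it_i=0$. At least two of the $t_i$ are nonzero, so $x_i,y_i\in\p$ for two indices $i$. It follows that $x_ly_l\in\p$ for every $l$, and hence $\dim(T_n/\p)\leq n-2$. Thus the singular locus has codimension at least three, and $T_n$ is a normal domain by Serre's criterion.

Take $P=(y_1,\dots,y_n)$ and $Q=(x_1,\dots,x_n)$, so that $a=b=n$ and $\sigma(P),\sigma(Q)\leq n-2$. For $n=3$, Proposition~\ref{prop: transfer}(1) gives an admissible pair of dimensions $2$ and $3$ over the four-dimensional ring $T_3$. For $n=4$, Proposition~\ref{prop: transfer}(2) gives an admissible pair of three-dimensional modules of finite projective dimension over the five-dimensional ring $T_4$.
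\end{proof}

\begin{remark}
In Theorem~\ref{thm: CI}(1), the ring $R_{n,r}$ and the module $N=R_{n,r}/Q$ are completions of graded objects. The module $M$ cannot be one, because Conjecture~\ref{conj: PS} holds in the graded case \cite{PS74}. The construction loses the grading at the equality $[R/(P,u)]=0$: in graded $K$-theory, the two copies of $R/P$ differ by a twist.
\end{remark}

For an admissible pair, write $\chi^R(M,N)=\sum_i(-1)^i\ell(\Tor_i^R(M,N))$. Roberts \cite{RobertsVanishing} and Gillet--Soul\'e \cite{GS} proved Serre's vanishing conjecture for two modules of finite projective dimension over a complete intersection. The corresponding positivity statement is false. KC \cite{KC} had disproved it over a reducible Cohen--Macaulay ring.

\begin{corollary}
The six-dimensional complete intersection
\[R=k[[x_1,\dots,x_4,y_1,\dots,y_4]]/(x_1y_1-x_2y_2,\ x_3y_3-x_4y_4)\]
has an admissible pair with $\pd(N)<\infty$, $\dim(M)+\dim(N)=\dim(R)$ and $\chi^R(M,N)=0$.
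\end{corollary}
\begin{proof}
The ring $T_4$ is the quotient of $R$ by the nonzerodivisor $x_1y_1-x_3y_3$. The two three-dimensional $T_4$-modules constructed above therefore have finite projective dimension over $R$, and $\chi^R(M,N)=0$ by Lemma~\ref{lem: chi zero}.
\end{proof}

\subsection{Counterexamples over isolated singularities}\label{sec: isolated}
Here Corollary~\ref{cor: cut} is needed only for an $\m$-primary ideal $I$.

\begin{proof}[Proof of Theorem~\ref{thm: isolated}]
Let $X=\mathbb{P}^1_k\times\mathbb{P}^{d-2}_k$ and $L=\omega_X^{-1}=\sO_X(2,d-1)$. By the K\"unneth formula, $H^i(X,L^j)=0$ for $0<i<d-1$ and all $j\in\mathbb{Z}$. So the section ring $\bigoplus_{j\geq0}H^0(X,L^j)$ is Cohen--Macaulay of dimension $d$. Its canonical module $\bigoplus_jH^0(X,\omega_X\otimes L^j)$ is free of rank one, and it is smooth away from the vertex. Its completion $R$ at the vertex is therefore a Gorenstein isolated singularity, and hence a normal domain.

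The cones over two distinct $k$-rational fibers of $X\to\mathbb{P}^1$ meet only at the vertex. They give primes $P,Q$ of $R$ such that $P+Q$ is $\m$-primary and $\dim(R/P)=\dim(R/Q)=d-1$.

For $1\leq m\leq d-2$, choose a prime $P'\supseteq P$ with $\dim(R/P')=m+1$. Corollary~\ref{cor: cut}, applied to $P'$ and a parameter ideal $I$, gives a module $M_m$ of finite projective dimension and dimension $m$ supported in $V(P)$. Let $M_0=R/I$. In the same way we get modules $N_n$ of finite projective dimension and dimension $n$ supported in $V(Q)$, for $0\leq n\leq d-2$. The pair $(M_{d-2},R/Q)$ proves (1), and the pairs $(M_m,N_n)$ prove (2).
\end{proof}

\subsection{Counterexamples to the grade conjecture}\label{sec: grade}
We now prove Theorem~\ref{thm: range}. The rings below are determinantal versions of the fiber products in \cite{Ma}, and the idea of enlarging the regular component in order to violate the grade conjecture comes from \cite[Section 2.4]{Ma}.

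\begin{proof}[Proof of Theorem~\ref{thm: range}]
The conditions are necessary by Proposition~\ref{prop: numerical bounds}. The values in (a) are realized over $k[[x_1,\dots,x_d]]$ by $M=k[[x_{g+1},\dots,x_d]]$ and $N=k[[x_1,\dots,x_n]]$. So assume (b), and put $e=g+m$ and $t=d-e$. Then $0\leq t\leq m$, $n\leq e$ and $2\leq m+1\leq e-1$.

Write $x=x_1,\dots,x_{e-1}$ and $y=y_1,\dots,y_{e-1}$, and let
\[R=\frac{k[[x,y,u]]}{(x_iy_j-x_jy_i,\ ux_i)_{i,j}},\qquad A=R/(u),\qquad B=R/(x)=k[[y,u]].\]
The ring $A$ is defined by the maximal minors of a generic $2\times(e-1)$ matrix. It is a Cohen--Macaulay domain of dimension $e$ \cite[Theorem 7.3.1]{BH}, and it is regular away from the closed point. Since $uR\cong B$, the exact sequence $0\to B\to R\to A\to0$ shows that $R$ is Cohen--Macaulay of dimension $e$.

Let $P=(y,u,x_{m+2},\dots,x_{e-1})$, so that $R/P=k[[x_1,\dots,x_{m+1}]]$. At a nonmaximal prime $\p\supseteq P$ some $x_i$ is invertible, so $R_\p=A_\p$ is regular. By Corollary~\ref{cor: cut}, applied to $P$, the element $x_{m+1}$ and a parameter ideal, there is an $R$-module $M$ of finite projective dimension with
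\[\Supp(M)=V(y,u,x_{m+1},\dots,x_{e-1}).\]
In particular $M\otimes_RB$ has finite length. The minimal free resolution of $M$ has length at most $e=\depth(B)$, so the acyclicity lemma gives $\Tor_i^R(M,B)=0$ for $i>0$.

Now let $v=v_1,\dots,v_t$ be new variables (there are none if $t=0$), and set
\[R'=R[[v]]/(v_lx_i)_{l,i},\qquad M'=M\otimes_RR'.\]
The spectrum of $R'$ is the union of $\Spec(A)$ and $\Spec(B[[v]])$, so $\dim(R')=e+t=d$. As an $R$-module, $R'$ is the direct sum of $R$ and a direct product of copies of $B$, one for each nonconstant monomial in $v$. Since $M$ has a resolution by finitely generated free modules, it follows that $\Tor_i^R(M,R')=0$ for $i>0$. Hence $M'$ has finite projective dimension over $R'$. Its support is the spectrum of
\[R'/(y,u,x_{m+1},\dots,x_{e-1})=k[[x_1,\dots,x_m,v]]/(v_lx_i)_{l,i},\]
so $\dim(M')=\max\{m,t\}=m$.

View $B$ as $R'/(x,v)$. Then $M'\otimes_{R'}B=M\otimes_RB$ has finite length, so $(M',B)$ is admissible. Proposition~\ref{prop: numerical bounds}(1) gives $e=\dim(B)\leq\grade(M')+m$, that is, $\grade(M')\geq g$. On the other hand, the prime $\p=(y,u,v,x_{m+1},\dots,x_{e-1})$ lies in $\Supp(M')$ and does not contain $x_1$. So $R'_\p=A_\p$ has dimension $e-m=g$, and $\grade(M')\leq g$.

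Finally, let $N$ be the quotient of $B$ by $e-n$ of its variables. Then $(M',N)$ is an admissible pair over $R'$ with the prescribed invariants.
\end{proof}

\appendix
\section{Some positive results}\label{app: positive}
\counterwithin{theorem}{section}
\setcounter{theorem}{0}

This appendix contains the bounds that our examples attain. The arguments are known. Proposition~\ref{prop: numerical bounds} follows the lines of \cite[Appendix B]{Ma}, and Proposition~\ref{prop: CI bound} is Hochster's argument \cite{Hochster}; compare \cite[Theorem 8.1]{Dao}. None of them uses Section 2.

\begin{proposition}\label{prop: numerical bounds}
Let $(M,N)$ be an admissible pair over a local ring $R$ of dimension $d$, and set $g=\grade(M)$, $m=\dim(M)$ and $n=\dim(N)$.
\begin{enumerate}
\item We have $g+m\leq d\leq g+2m$ and $n\leq g+m$.
\item If $g\leq1$ or $m=0$, then $d=g+m$ and $n\leq g$. In particular, this holds if $m\geq d-1$.
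\end{enumerate}
\end{proposition}
\begin{proof}
(1) We have $g\leq\height(\Ann_R(M))\leq d-m$. By Ischebeck's theorem \cite[Theorem 17.1]{Matsumura}, $\Ext^i_R(M,R)=0$ for $i<\depth(R)-m$, so $\depth(R)\leq g+m$. The intersection theorem and the Auslander--Buchsbaum formula now give
\[n\leq\pd(M)\leq\depth(R)\leq g+m.\]
The quotient of $R$ by a system of parameters for $M$ has dimension at least $d-m$ and forms an admissible pair with $M$. Applying the last inequality to this pair gives $d-m\leq g+m$.

(2) The case $m=0$ is contained in (1). If $g=0$, then $\Ann_R(M)=0$ by \cite[Corollary 20.13]{Eisenbud}, so $m=d$ and $n=0$. If $g=1$, then the MacRae invariant of $M$ is generated by a nonzerodivisor $z\in\m$ with $V(z)\subseteq\Supp(M)$, see \cite[Lemma (0.1)]{Foxby}. Thus $m\geq d-1$, and equality holds by (1). Moreover $N/zN$ has finite length, so $n\leq1$. Finally, $m\geq d-1$ implies $g\leq1$ by (1).
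\end{proof}

\begin{corollary}\label{cor: minimal}
Suppose an admissible pair $(M,N)$ over a local ring $R$ of dimension $d$ violates the dimension inequality. Then $d\geq3$. If $R$ is a domain, then $d\geq4$. If $\pd(N)<\infty$, then $d\geq5$.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop: numerical bounds}(2) we have $1\leq\dim(M)\leq d-2$, so $d\geq3$. If $R$ is a domain, then $N$ cannot have full support, so $d<\dim(M)+\dim(N)\leq2d-3$. If $\pd(N)<\infty$, then $\dim(N)\leq d-2$ by symmetry, so $d<2d-4$.
\end{proof}

\begin{lemma}\label{lem: chi zero}
Let $S$ be a local ring, let $f$ be a nonzerodivisor in its maximal ideal, and let $(M,N)$ be an admissible pair over $R=S/(f)$. Then $(M,N)$ is admissible over $S$, and $\chi^S(M,N)=0$.
\end{lemma}
\begin{proof}
Since $\pd_S(R)=1$, we have $\pd_S(M)<\infty$. In the change of rings exact sequence
\[\cdots\to\Tor_{i-1}^R(M,N)\to\Tor_i^S(M,N)\to\Tor_i^R(M,N)\to\Tor_{i-2}^R(M,N)\to\cdots,\]
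all terms have finite length and only finitely many are nonzero. Hence $\chi^S(M,N)=\chi^R(M,N)-\chi^R(M,N)=0$.
\end{proof}

Let $S$ be a regular local ring and $(M,N)$ an admissible pair over $S$. Serre \cite{Serre} proved that $\dim(M)+\dim(N)\leq\dim(S)$. We say that $S$ \emph{satisfies positivity} if $\chi^S(M,N)>0$ whenever equality holds. Serre proved this when $S$ contains a field or is unramified, and the recent preprints \cite{OpenAI,MaPositivity,Lau} prove it in general.

\begin{proposition}\label{prop: CI bound}
Let $R$ be a local ring with $\widehat R\cong S/(f_1,\dots,f_r)$, where $r\geq1$, $S$ is a regular local ring that satisfies positivity, and $f_1,\dots,f_r$ is a regular sequence. Then every admissible pair over $R$ satisfies
\[\dim(M)+\dim(N)\leq\dim(R)+r-1.\]
\end{proposition}
\begin{proof}
We may assume that $R$ is complete. Since $R$ has finite projective dimension over $S/(f_1)$, the pair $(M,N)$ is admissible over $S/(f_1)$. Lemma~\ref{lem: chi zero} gives $\chi^S(M,N)=0$. By positivity, $\dim(M)+\dim(N)<\dim(S)=\dim(R)+r$.
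\end{proof}

\end{document}
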